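\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tcN}{{\widetilde{\mathcal{N}}}}
\newcommand{\tU}{{\widetilde{U}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\tilt}{\mathsf{T}}
\newcommand{\coweyl}{\mathsf{N}}
\newcommand{\Waff}{W_{\mathrm{aff}}}
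\newcommand{\fW}{{}^{\mathrm{f}}W}
\newcommand{\uN}{\underline{N}}
\newcommand{\Db}{D^{\mathrm{b}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gfd}{gfd}
\DeclareMathOperator{\wfd}{wfd}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{The Humphreys conjecture in good characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bG$ be a connected reductive group with simply connected derived subgroup, over an algebraically closed field of good characteristic $p>0$. We prove that the support variety of every indecomposable tilting $\bG$-module is the nilpotent orbit closure predicted by Humphreys. The prime $p$ is allowed to be smaller than the Coxeter number $h$.

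For $p>h$, we also prove the scheme-theoretic form of the conjecture, as well as the classification of antispherical $p$-cells conjectured by Achar, Hardesty, and Riche.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Humphreys conjecture}

Let $\bk$ be an algebraically closed field of characteristic $p>0$, and let $\bG$ be a connected reductive $\bk$-group with simply connected derived subgroup and Coxeter number $h$. Write $\bG_1$ for its Frobenius kernel, and $\cN$ for the nilpotent cone of $G=\bG/\bG_1$. The \emph{support variety} $\sV(M)$ of a $\bG$-module $M$ is the support of $\Ext^\bullet_{\bG_1}(M,M)$ over the even cohomology ring of $\bG_1$. It is a closed $G$-stable subset of $\cN$.

A dominant weight $\lambda$ lies in the lower closure of a unique alcove. It thus determines a two-sided Kazhdan--Lusztig cell and, through Lusztig's bijection~\cite{L}, a nilpotent orbit $C(\lambda)$. Humphreys~\cite{Hu} conjectured that for $p\ge h$, the indecomposable tilting module $\tilt(\lambda)$ satisfies
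\begin{equation}\label{eqn:hum}
\sV(\tilt(\lambda))=\overline{C(\lambda)}.
\end{equation}
Both sides make sense for any good prime. For $p>h$, the cohomology ring of $\bG_1$ is $\bk[\cN]$, and there are two variants of the conjecture. The \emph{relative} version concerns $H^\bullet(\bG_1,M)$ in place of $\Ext^\bullet_{\bG_1}(M,M)$. The \emph{scheme-theoretic} versions assert that the annihilators of these two modules are radical ideals. The following cases were known; see~\cite[\S3]{AR2} for a recent survey.
\begin{description}
\item[Quantum groups] The analogous problem at a complex root of unity was solved by Ostrik~\cite{O} in type $A$, and by Bezrukavnikov~\cite{B2} in general.
\item[Type $A$] Hardesty~\cite{Ha} proved~\eqref{eqn:hum} for $p>h$, and Achar--Hardesty~\cite{AH1} proved the scheme-theoretic version. Cooper~\cite{C} formulated a conjecture for all $p$, and computed the support varieties for $p=2$.
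\item[Large primes] Achar, Hardesty, and Riche~\cite{AHR1} proved the inclusion ``$\supset$'' for $p>h$, and equality for $p$ above an unknown bound. The scheme-theoretic versions are also known for $p\gg0$.
\item[The relative version] Achar and Hardesty~\cite{AH2} proved the set-theoretic relative conjecture for all $p>h$.
\end{description}

We prove~\eqref{eqn:hum} for \emph{every good prime} and every dominant weight (Theorem~\ref{thm:hum}). We also prove both scheme-theoretic versions for all $p>h$ (Theorem~\ref{thm:scheme}). These are~\cite[Conjectures~3.6 and~3.7]{AR2}; see also~\cite[Conjecture~5.7]{AHR2}. Bad primes are not considered.

\subsection{Silting complexes and characters}

We build on the silting complexes on $\cN$ constructed in~\cite{AH2}, and add three ingredients.

The first is a bound on the good filtration dimension of \emph{arbitrary} subquotients of $\fg^{\otimes n}$, where $\fg$ is the Lie algebra of $G$. We deduce it from an asymptotic bound, using a doubling argument of Mazorchuk and Ovsienko~\cite{MO}. It implies that silting complexes have radical annihilators in every pretty good characteristic.

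The second is the observation that the support of a silting object on the Springer resolution is detected in the Grothendieck group, which does not depend on $p$. It follows that for good $p$, the $p$-canonical basis of the antispherical module is compatible with the filtration by ordinary cells.

The third replaces the link between $\bG_1$-cohomology and coherent sheaves, which is not available for $p\le h$. We show that a single value of the character of a tilting module decides whether a given orbit lies in its support variety. For the regular orbit, this is the familiar description of negligible modules by quantum dimensions (cf.~\cite{GM}); characters at roots of unity were used to obtain lower bounds on supports in~\cite{O,NPV}. We study this value by means of the character formula of Riche and Williamson~\cite{RW} and a minimum principle, suggested by the use of harmonic polynomials in~\cite{ABM}.

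\subsection{Application to \texorpdfstring{$p$}{p}-cells}

Suppose $p>h$. By~\cite{AH2}, the indecomposable tilting modules with nonzero $\bG_1$-cohomology are labelled by pairs $(C,X)$, where $C$ is an orbit and $X$ is an indecomposable tilting module for its reductive centralizer. We show that two of them generate the same thick tensor ideal if and only if the orbits agree and the two modules for the centralizer generate the same thick tensor ideal (Theorem~\ref{thm:cells}). This proves~\cite[Conjecture~5.5]{AHR2}. We do not determine all inclusions between ideals attached to different orbits.

\subsection{Notation and terminology}

Our conventions on gradings and co-$t$-structures are those of~\cite{AH2}, and statement numbers refer to the arXiv version of that paper. Thus $\la n\ra$ lowers $\Gm$-weights by $n$, we have $\Hom(D_{\ge0},D_{\le-1})=0$, and objects of the coheart are called \emph{silting}. We put $\{n\}=[n]\la-n\ra$ and $D(Y)=\Db\mathsf{Coh}^{G\times\Gm}(Y)$. Functors between such categories are derived. The notation $M\mid M'$ means that $M$ is a retract of $M'$.

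\subsection{Contents of the paper}

Section~\ref{sec:reps} contains the bound on good filtration dimension, and Section~\ref{sec:prelim} collects the results we quote. Sections~\ref{sec:ann} and~\ref{sec:springer} treat the nilpotent cone and the Springer resolution. The character criterion is proved in Section~\ref{sec:jordan}, and the Humphreys conjecture in Section~\ref{sec:hum}. Section~\ref{sec:cells} is devoted to $p$-cells.

\section{Group representations}\label{sec:reps}

Let $K$ be a connected reductive group. For a finite-dimensional $K$-module $M$, let $\gfd M$ be the largest $i$ such that $\Ext^i_K(\Delta,M)\ne0$ for some Weyl module $\Delta$, and put $\wfd M=\gfd M^*$. These numbers are finite and subadditive on tensor products, and their value on an extension is at most the larger of their values on the two ends. An exact sequence $0\to M_r\to\cdots\to M_0\to M\to0$ gives
\begin{equation}\label{eqn:res}
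\wfd M\le\max_i\,(i+\wfd M_i).
\end{equation}
Recall that $\Db\mathsf{Rep}(K)$ is the bounded homotopy category of tilting modules. Let $M\mapsto{}^\tau M$ be the contravariant duality that fixes simple modules, and hence tilting modules~\cite[II.2.12, E.6]{J1}. The next lemma is due to Mazorchuk and Ovsienko~\cite{MO}; we recall the argument.

\begin{lem}\label{lem:double}
For $M\ne0$, we have $\gfd(({}^\tau M)^*\otimes M)\ge2\gfd M$.
\end{lem}
\begin{proof}
Represent $M$ by a bounded complex $T^\bullet$ of tilting modules whose differentials lie in the radical of the category of tilting modules. Its top degree $t$ is at least $\gfd M$. The complex $({}^\tau T^\bullet)[-2t]$ lives in degrees $\ge t$, so an isomorphism ${}^\tau T^t\to T^t$ defines a chain map from it to $T^\bullet$. The components of a null-homotopic map lie in the radical, so this map is not null-homotopic. Thus $\Ext^{2t}_K(\bk,({}^\tau M)^*\otimes M)\ne0$.
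\end{proof}

\begin{prop}\label{prop:gfd}
Let $\fv\neq0$ be a self-dual $K$-module such that $\gfd\bigwedge^i\fv\le i-1$ for all $i\ge1$. For $n\ge1$, every subquotient $M$ of $\fv^{\otimes n}$ satisfies $\gfd M<2n$.
\end{prop}
\begin{proof}
Let $\sC_n$ be the class of finite-dimensional modules all of whose composition factors occur in $\fv^{\otimes n}$. It is stable under both dualities, and $\sC_n\otimes\sC_n\subset\sC_{2n}$. The functions $\gfd$ and $\wfd$ therefore have a common maximum $g(n)$ on $\sC_n$, and Lemma~\ref{lem:double} gives $g(2n)\ge2g(n)$. Put $e=(\dim\fv)^2$ and $\gamma=2-2/e$. It is enough to find a constant $c$ such that
\begin{equation}\label{eqn:asymp}
g(n)\le\gamma n+c\qquad\text{for all $n$,}
\end{equation}
since then $g(n)\le2^{-r}g(2^rn)\le\gamma n+2^{-r}c$ for all $r$.

Let $E=\fv^{\oplus\dim\fv}$. Its exterior powers are self-dual, and are sums of tensor products of exterior powers of $\fv$. Hence $\wfd\bigwedge^iE\le i-1$ for $i\ge1$. The Koszul complex and~\eqref{eqn:res} give, for $m\ge1$,
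\[
\wfd\Sym^mE\le\max_{1\le i\le\min(m,e)}\big(2i-2+\wfd\Sym^{m-i}E\big).
\]
As $2i-2\le\gamma i$ for $i\le e$, induction shows that $\wfd\Sym^mE\le\gamma m$.

Let $R_n\subset\bk[K]$ be the span of the matrix coefficients of $\fv^{\otimes n}$, with the right regular action. Then $R_n\in\sC_n$, and every simple module $L\in\sC_n$ embeds in $R_n$. Choose $L$ and an induced module $N$ with $\Ext^{g(n)}(L,N)\ne0$. Since $\Ext^{g(n)+1}(R_n/L,N)=0$, we find that $\wfd R_n=g(n)$.

Finally, $R=\bigoplus_nR_n$ is a graded equivariant quotient of $\Sym E$. By Hilbert's syzygy theorem, it has a finite resolution by graded equivariant $\Sym E$-modules that are free of finite rank. Each of these is filtered, by the degrees of its generators, with finitely many subquotients $N'\otimes\Sym E$, where $N'$ is finite-dimensional and lies in a single nonnegative degree. Taking components of degree $n$ and applying~\eqref{eqn:res}, we obtain~\eqref{eqn:asymp}.
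\end{proof}

\section{Preliminaries on nilpotent orbits}\label{sec:prelim}

From now on, $p$ is good. In statements involving only $G$, we also allow characteristic $0$.

\subsection{Associated cocharacters}\label{ss:cochar}

Nilpotent orbits are labelled by their weighted Dynkin diagrams, which we regard as dominant cocharacters $\phi_C$. The labels and the closure order $\le$ do not depend on the characteristic~\cite{P,Sp}. We use them to identify orbits over different fields, and orbits for $\bG$ with orbits for $G$.

Let $\fg=\bigoplus\fg_i$ be the grading defined by $\phi_C$. By~\cite{P}, we have $\overline C=G\cdot\fg_{\ge2}$, and there is an element $x\in C\cap\fg_2$ for which $\phi_C$ is an associated cocharacter and is optimal in the sense of Kempf and Rousseau. For quasi-simple $G$, optimality has the following consequence. Write $x=\sum x_\alpha$ as a sum of root vectors for any maximal torus containing the image of $\phi_C$. For a rational cocharacter $\psi$ of that torus, and a Weyl group invariant Euclidean norm,
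\begin{equation}\label{eqn:kempf}
\text{if $\la\alpha,\psi\ra\ge2$ whenever $x_\alpha\ne0$, then $|\psi|\ge|\phi_C|$.}
\end{equation}

\subsection{Cells}\label{ss:cells}

Let $\bX$, $\Phi$, and $W$ be the weight lattice, root system, and Weyl group. Let $\Waff=W\ltimes\Z\Phi$, and let $\fW$ be the set of $w\in\Waff$ that are minimal in $Ww$. Write $b_w,{}^pb_w\in\Z\Waff$ for the Kazhdan--Lusztig and $p$-canonical basis elements at $v=1$, normalized so that $b_s=1+s$. We put ${}^0b_w=b_w$. By~\cite[\S4]{JW}, both bases have nonnegative structure constants, and
\[
{}^pb_w=\sum_y m_{y,w}b_y
\]
for a unitriangular matrix of nonnegative integers $m_{y,w}$. For fixed $w$, we have ${}^pb_w=b_w$ when $p\gg0$. If $s$ is a simple reflection with $ws<w$, then ${}^pb_ws={}^pb_w$, and $ys<y$ whenever $m_{y,w}\neq0$. The same holds on the left.

Let $\cM=\sgn\otimes_{\Z W}\Z\Waff$, and put $N_w=1\otimes w$, $\uN_w=1\otimes b_w$, and ${}^p\uN_w=1\otimes{}^pb_w$. Each of these families, for $w\in\fW$, is a basis of $\cM$, and the last two vanish for $w\notin\fW$. We write ${}^p\uN_w=\sum_{y\in\fW}{}^pn_{y,w}N_y$.

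Let $C_w$ be the orbit attached to the two-sided cell of $w$. We orient the cell preorders so that the identity is maximal. Then $y\le_{LR}w$ implies $C_y\le C_w$~\cite{B3}.

\subsection{Silting complexes}\label{ss:silt}

In this subsection the characteristic is pretty good for $G$, as in~\cite[\S3]{AH2}. This holds if it is very good, and in particular if $p>h$.

Let $C$ and $x$ be as above, and let $H$ be the centralizer of $\phi_C$ in $G^x$. The order of $H/H^\circ$ is invertible in $\bk$, so $H$ has a theory of tilting modules, and $\gfd$ may be computed over $H^\circ$. Taking the fiber at $x$ identifies equivariant sheaves on $C$ with representations of $\Gm\ltimes G^x$, where $t\in\Gm$ acts through $(\phi_C(t),t)$. We regard $H$-modules as such representations, of $\Gm$-weight $0$. Put $\partial C=\overline C\smallsetminus C$ and $\cN_C=\cN\smallsetminus\partial C$, and let $j_C:C\to\fg\smallsetminus\partial C$ be the inclusion. We use the following results from~\cite{AH2}.

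\begin{enumerate}
\item[(S1)] Restriction from $G$ to $H$ preserves good filtrations. The $G$-module $\fg$ is self-dual, and $\gfd\bigwedge^i\fg\le i-1$ for $i\ge1$ (Theorem~3.1, Lemma~4.2).
\item[(S2)] The normal space $V_x=\fg/[x,\fg]$ has $\Gm$-weights $\le-2$. For a sheaf $X$ on $C$, we have $\mathcal H^{-i}(j_C^*j_{C*}X)\cong X\otimes\bigwedge^iV_x^*$ (Lemma~4.1, Corollary~4.4).
\item[(S3)] The sums of objects $X\{n\}$, with $X$ a tilting $H$-module, form the coheart of a bounded co-$t$-structure on $D(C)$. If $N$ is an $H$-module with $\gfd N\le i$, then $N\la d\ra\in D(C)_{\le i-d}$ (Proposition~2.2, Lemma~2.5).
\item[(S4)] For each $G$-stable open $U\subset\cN$, there is a bounded co-$t$-structure on $D(U)$. Restriction $D(\cN)\to D(U)$ preserves silting objects and is full on them. The sheaf $\cO_\cN$ is silting (Theorem~6.8, Lemma~6.9, Theorem~7.2).
\item[(S5)] For each indecomposable tilting $H$-module $X$, there is a silting object $\cS(C,X)\in D(\cN)$ with support $\overline C$, whose restriction to $\cN_C$ is the push-forward of $X\{-a\}$, where $2a$ is the codimension of $C$ in $\cN$. Regarded as a complex on $\fg$, it satisfies
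\[
j_{C'}^*\cS(C,X)\in D(C')_{\ge0},\qquad j_{C'}^!\cS(C,X)\in D(C')_{\le0}
\]
for all $C'\le C$ (Lemmas~4.5 and~6.7).
\item[(S6)] Let $p>h$. The Lusztig--Vogan bijection labels the indecomposable tilting $\bG$-modules with nonzero $\bG_1$-cohomology by the pairs $(C,X)$. The module $\tilt(C,X)$ with label $(C,X)$ has highest weight $\lambda$ satisfying $C(\lambda)=C$, and there is an isomorphism of graded $G$-equivariant $\bk[\cN]$-modules
\[
H^\bullet(\bG_1,\tilt(C,X))\cong\bigoplus_iR^i\Gamma(\cN,\cS(C,X))\la-i\ra
\]
(Theorem~8.1, Remark~8.2).
\end{enumerate}
Since tensor products of tilting modules are tilting, (S3) implies that
\begin{equation}\label{eqn:tensor}
D(C)_{\le i}\otimes D(C)_{\le j}\subset D(C)_{\le i+j}.
\end{equation}

\section{The nilpotent cone}\label{sec:ann}

We keep the assumptions of \S\ref{ss:silt}.

\begin{lem}\label{lem:conormal}
Let $n\ge1$, and let $\cF$ be an equivariant subsheaf of the $n$th symmetric power of the conormal bundle of $C$ in $\fg$. Then $\cF^*\in D(C)_{\le-1}$.
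\end{lem}
\begin{proof}
The fiber of $\cF^*$ is a subquotient of $V_x^{\otimes n}$. By (S2), its composition factors have the form $N\la d\ra$, where $d\ge2n$ and $N$ is an $H$-subquotient of $\fg^{\otimes n}$. By (S1), Proposition~\ref{prop:gfd} applies to $K=H^\circ$ and $\fv=\fg$. Thus $\gfd N\le2n-1$, and the claim follows from (S3).
\end{proof}

\begin{thm}\label{thm:ann}
The annihilator of $R^\bullet\Gamma(\cN,\cS(C,X))$ is the ideal of all functions vanishing on $\overline C$.
\end{thm}
\begin{proof}
Regard $\cS=\cS(C,X)$ as an object of $D(\fg)$. Let $\cA=R\mathcal Hom_\fg(\cS,\cS)$, and let $\cI\subset\cO_\fg$ be the radical ideal of $\overline C$. We claim that
\[
\Hom_{D(U)}(\cI|_U,\cA|_U)=0
\]
whenever $U$ is the complement in $\fg$ of a closed $G$-stable subset of $\overline C$. For $U=\fg$, the claim says that the composition $\cI\to\cO_\fg\to\cA$ vanishes. Passing to $H^0$, we get $f\cdot\mathrm{id}_\cS=0$ for every $f\in\Gamma(\cI)$. Since $\cS$ has support $\overline C$, this proves the theorem.

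We prove the claim by induction on the number of orbits in $U\cap\overline C$. If there are none, then $\cA|_U=0$. Otherwise, choose one, say $C'$, that is closed in $U$, and let $\cJ\supset\cI$ be its ideal sheaf. For the rest of the proof we work on $U$.

Let $u:\cI\to\cA$ be a morphism. By induction it vanishes on $U\smallsetminus C'$, so it factors through $R\Gamma_{C'}\cA$. As in the proof of~\cite[Lemma~6.6]{AH2}, the latter object is represented by a bounded-below complex of injective equivariant quasicoherent sheaves supported set-theoretically on $C'$. A chain map from the coherent sheaf $\cI$ to this complex kills $\cJ^m\cI$ for some $m$. By the Artin--Rees lemma, $u$ therefore factors through $\cI/(\cI\cap\cJ^r)$ for some $r$.

This quotient has a finite filtration with subquotients
\[
(\cI\cap\cJ^n)/(\cI\cap\cJ^{n+1})\subset\cJ^n/\cJ^{n+1},\qquad1\le n<r.
\]
Each has the form $j_{C'*}\cF$, with $\cF$ as in Lemma~\ref{lem:conormal} for the orbit $C'$. Adjunction and the projection formula give
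\[
\Hom(j_{C'*}\cF,\cA)\cong\Hom(j_{C'}^*\cS,\ \cF^*\otimes j_{C'}^!\cS).
\]
On the right, the first argument lies in $D(C')_{\ge0}$ by (S5). The second lies in $D(C')_{\le-1}$ by (S5), Lemma~\ref{lem:conormal}, and~\eqref{eqn:tensor}. So these groups vanish, and $u=0$.
\end{proof}

\section{The Springer resolution}\label{sec:springer}

In this section, $G$ is quasi-simple and simply connected.

\subsection{Exotic parity objects}\label{ss:exotic}

Assume for now that $p$ is either $0$, or odd and very good. Let $\mu:\tcN\to\cN$ be the Springer resolution. For a $G$-stable open set $U\subset\cN$, put $\tU=\mu^{-1}(U)$, and let $D_0(\tU)$ be the direct factor of $D(\tU)$ on which the center of $G$ acts trivially. Let $\mathsf K(\tU)$ be its Grothendieck group, modulo the relations $[\cF\{1\}]=[\cF]$. We write $\supp_\cN\cF=\mu(\supp\cF)$. The following facts are known.

\begin{enumerate}
\item[(E1)] The category $D_0(\tcN)$ has a bounded co-$t$-structure with Krull--Schmidt coheart $\sP$. The indecomposable objects of $\sP$ are the exotic parity objects $\fE_w\{n\}$, for $w\in\fW$ and $n\in\Z$. The functor $\mu_*$ takes them to silting objects~\cite[\S3 and Theorem~4.5]{AH1}.
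\item[(E2)] Each simple reflection $s\in\Waff$ gives an endofunctor $\Xi_s$ of $D_0(\tcN)$ that preserves $\sP$. It is self-adjoint up to a twist $\{n\}$, and is a composition of integral transforms with kernels supported on $\tcN\times_\cN\tcN$. Call a composition of $\Xi_s$'s and twists $\{n\}$ a \emph{Bott--Samelson functor}. Each $\fE_w$ is a summand of $B\cO_\tcN$ for some such functor $B$. See~\cite[\S3]{AHR1}, and~\cite[\S9]{AR1} for the adjunctions.
\item[(E3)] The costandard exotic sheaves are defined over $\Z$. Sending their classes to the $N_y$ identifies $\mathsf K(\tcN)$ with $\cM$, and $\Xi_s$ acts by $1+s$~\cite[\S3]{AHR1}. We have $[\fE_w]={}^p\uN_w$. Indeed, the equivalence of~\cite{MR} identifies $\fE_w$ with an indecomposable mixed tilting perverse sheaf on the dual affine Grassmannian, whose multiplicities are computed in~\cite[\S7]{AMRW}.
\item[(E4)] For $p>0$, the object $\fE_w$ is obtained by base change from a bounded complex of equivariant coherent sheaves over $\Z_p$. For $p=0$, it is a simple exotic sheaf, and is defined over $\mathbb Q$~\cite[\S3]{AHR1}. In the latter case, $\mu_*\fE_w$ has support $\overline{C_w}$ if $w$ is minimal in $WwW$, and is zero otherwise~\cite{B2,B3}.
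\end{enumerate}

Let $Z=\cN\smallsetminus U$. The category $D_0(\tU)$ is the Verdier quotient of $D_0(\tcN)$ by the objects with $\supp_\cN\cF\subset Z$. By (E2), a Bott--Samelson functor $B$ has a right adjoint $B'$ that is again a Bott--Samelson functor, and neither of them enlarges $\supp_\cN$. The adjunction therefore descends to the quotient. We obtain isomorphisms
\begin{equation}\label{eqn:adj}
\Hom\big((B\cO_\tcN)|_\tU,\cF|_\tU\big)\cong\Hom\big(\cO_U,(\mu_*B'\cF)|_U\big),
\end{equation}
compatible with restriction from $\cN$ to $U$.

\begin{prop}\label{prop:kernel}
The kernel of the restriction map $\cM=\mathsf K(\tcN)\to\mathsf K(\tU)$ is spanned by the elements ${}^p\uN_w$ such that $\supp_\cN\fE_w\subset Z$.
\end{prop}
\begin{proof}
If $\cF\in\sP$, then $\mu_*B'\cF$ is silting. By~\eqref{eqn:adj}, (S4), and (E2), we conclude that for $\cF,\cF'\in\sP$, the group $\Hom(\cF'|_\tU,\cF|_\tU[n])$ vanishes for $n>0$, and the map
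\[
\Hom(\cF',\cF)\to\Hom(\cF'|_\tU,\cF|_\tU)
\]
is surjective.

Thus the nonzero objects among the $\fE_w\{n\}|_\tU$ have local endomorphism rings. They are pairwise nonisomorphic, because mutually inverse isomorphisms would lift to maps on $\tcN$ whose two compositions are units. They generate $D_0(\tU)$, so their direct sums form a silting subcategory, that is, the coheart of a bounded co-$t$-structure~\cite[Proposition~2.5]{AH1}. By~\cite[Theorem~5.3.1]{Bo}, the Grothendieck group of $D_0(\tU)$ is the split Grothendieck group of this coheart. The classes of the nonzero $\fE_w|_\tU$ therefore form a basis of $\mathsf K(\tU)$.
\end{proof}

The next lemma is a form of Bezrukavnikov's theorem in the quantum case.

\begin{lem}\label{lem:char0}
In characteristic $0$, we have $\supp_\cN\fE_w=\overline{C_w}$ for all $w\in\fW$.
\end{lem}
\begin{proof}
By (E3), $\fE_y$ is a summand of some $B\fE_w$ exactly when $y\le_Rw$. The distinguished involution in the right cell of $w$ is minimal in its double coset, so (E4) gives $\supp_\cN\fE_w\supset\overline{C_w}$. It also shows that every $\mu_*B'\fE_w$ vanishes on $U=\cN\smallsetminus\overline{C_w}$. By~\eqref{eqn:adj} and (E2), we get $\End(\fE_w|_\tU)=0$.
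\end{proof}

\subsection{The \texorpdfstring{$p$}{p}-canonical basis}

We now allow $p$ to be any good prime.

\begin{thm}\label{thm:pcan}
If $y,w\in\fW$ and $m_{y,w}\ne0$, then $C_y\le C_w$.
\end{thm}
\begin{proof}
Suppose first that $G$ is not of type $A$. Then $p$ is odd and very good, and \S\ref{ss:exotic} applies. We work over $\Z_p$, and begin with two observations. First, for an orbit $C$, let $P$ be the parabolic subgroup with Lie algebra $\fg_{\ge0}$, and let $Z_C$ be the image of the proper map $G\times^P\fg_{\ge2}\to\fg$ over $\Z_p$. It is closed and irreducible, and its geometric fibers are the closures of $C$ in characteristics $0$ and $p$. Second, the class of an equivariant complex on $\tcN$ is determined by the character of its derived fiber at the base point of the zero section. Hence the two fibers of a complex defined over $\Z_p$ have the same class in $\cM$.

Let $C=C_w$. Let $\cM^0$ and $\cM^p$ be the kernels in Proposition~\ref{prop:kernel} for $Z=\overline C$, in characteristics $0$ and $p$. Extend each cohomology sheaf of the object $\fE_w$ over $\mathbb Q_p$ to an equivariant coherent sheaf that is flat over $\Z_p$. By Lemma~\ref{lem:char0}, these extensions are supported over $Z_C$. Reducing them modulo $p$, we see that $\uN_w\in\cM^p$. The coefficient of ${}^p\uN_w$ in $\uN_w$ is $1$, so Proposition~\ref{prop:kernel} shows that
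\[
\supp_\cN\fE_w\subset\overline C\qquad\text{in characteristic $p$.}
\]

Now lift this object to $\Z_p$, using (E4). The support of the lift has closed image in $\fg$. If the geometric generic fiber of this image contains an orbit $C'$, then the image contains $Z_{C'}$, and passing to special fibers gives $C'\le C$. So the generic fiber of the lift is supported over $\overline C$, and its class ${}^p\uN_w$ lies in $\cM^0$. By Proposition~\ref{prop:kernel} and Lemma~\ref{lem:char0}, $\cM^0$ is spanned by the $\uN_y$ with $C_y\le C$, as required.

In type $A$, we show for any $p$ that each $w\in\Waff$ has the following property:
\begin{equation}\label{eqn:typeA}
m_{y,w}\ne0\quad\Longrightarrow\quad y\le_{LR}w.
\end{equation}
Suppose that $w$ is in the two-sided cell of the longest element $w_J$ of a parabolic subgroup, and that $J$ lies in the left or right descent set of $w$. Then each such $y$ has these descents as well, so $y\le_{LR}w_J$, and~\eqref{eqn:typeA} holds. In rank one, every element is of this kind. In higher rank, every element is joined to one of this kind by star operations~\cite[Proposition~9.3.7]{Sh}; see also~\cite[\S2.2]{X}. In simply laced type, star operations preserve both two-sided cells and two-sided $p$-cells, for every $p$~\cite[\S4]{Je}. Finally, if ${}^pb_w$ occurs in ${}^pb_{w'}b_s$ or $b_s\,{}^pb_{w'}$, then by positivity, each $y$ with $m_{y,w}\ne0$ satisfies $y\le_{LR}y'$ for some $y'$ with $m_{y',w'}\ne0$. Thus star operations preserve~\eqref{eqn:typeA}.
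\end{proof}

\section{Jordan blocks of tilting modules}\label{sec:jordan}

In this section, $\bG$ is quasi-simple and simply connected. Fix an orbit $C$, and choose $x\in\operatorname{Lie}\bG$ and $\phi=\phi_C$ as in \S\ref{ss:cochar}. By~\cite{FP,SFB}, $C$ is contained in $\sV(M)$ if and only if $x^{[p]}=0$ and $M$ is not free over $\bk[t]/(t^p)$, with $t$ acting by $x$.

Assume that $x^{[p]}=0$. Any $\bG$-module $M=\bigoplus M_j$ is graded by $\phi$, and $x$ acts with degree $2$. So $M$ is a sum of graded Jordan blocks $J(m,c)$, with $1\le m\le p$ and $c\in\Z$, where $J(m,c)$ has weights $c-m+1,c-m+3,\dots,c+m-1$. Put
\[
\mathsf h(M)=\ker(x|_M)/x^{p-1}M.
\]
A block with $m<p$ contributes a line of weight $c+m-1$ to $\mathsf h(M)$, and a free block contributes nothing. The functor $\mathsf h$ is half-exact, being a cohomology group of the periodic complex with differentials $x$ and $x^{p-1}$.

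\begin{lem}\label{lem:bounded}
The weights of $\mathsf h(M)$ are bounded above, uniformly over all modules $M$ with a good filtration.
\end{lem}
\begin{proof}
By half-exactness, it suffices to bound the weights of $\mathsf h(R)$, where $R=\bigoplus_\lambda\coweyl(\lambda)$ is the sum of all induced modules. This is the ring of functions on $\bG/\mathbf U$, for a maximal unipotent subgroup $\mathbf U$. It is generated by the $\coweyl(\varpi)$ with $\varpi$ fundamental~\cite[II.14.20]{J1}. Since $x$ acts by a derivation, $\mathsf h(R)$ is a finitely generated module over the subalgebra of $p$th powers. Let
\[
I=\{u\in R\mid u^p\,\mathsf h(R)=0\}.
\]
It is enough to show that every $f\in\coweyl(\varpi)$ of positive weight lies in the radical of the ideal $I$. Let $\mathfrak m\supset I$ be a maximal ideal.

We first claim that $x(R)\subset\mathfrak m$. If not, there is an element $g\in\mathfrak m$ with $x(g)\notin\mathfrak m$. Then $u=x^{p-1}(g^{p-1})$ is congruent to $(p-1)!\,x(g)^{p-1}$ modulo $\mathfrak m$, so $u\notin\mathfrak m$. But $u\in\ker x$, and $ur=x^{p-1}(g^{p-1}r)$ for all $r\in\ker x$. Thus $u\in I$, a contradiction.

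Evaluation at $\mathfrak m$ is therefore a vector $v$ in the Weyl module $\coweyl(\varpi)^*$ with $xv=0$. It lies in the closed cone formed by the conjugates of the highest weight line, because this is true at all points of the dense subset $\bG/\mathbf U\subset\operatorname{Spec}R$. To show that $v(f)=0$, we may assume that $v\ne0$, and it suffices to prove that the nonzero component $v'$ of $v$ of lowest weight has weight $\ge0$.

The vector $v'$ is a limit of multiples of $\phi(t)v$, so it lies in the same cone, and $xv'=0$. The stabilizer of $\bk v'$ is a parabolic subgroup containing the image of $\phi$. Choose a maximal torus of it that contains this image. Then $v'$ is an extremal weight vector, whose weight $\chi$ is conjugate to a fundamental weight. Write $x=\sum x_\alpha$. Each $x_\alpha$ kills $v'$, since the vectors $x_\alpha v'$ have distinct weights.

Suppose $x_\alpha\ne0$ and $\la\chi,\alpha^\vee\ra<0$. Then the root spaces for both $\alpha$ and $-\alpha$ kill $v'$, so $p$ divides $\la\chi,\alpha^\vee\ra$. This is impossible, as a good prime exceeds all coefficients of coroots in the basis of simple coroots. Hence $\la\chi,\alpha^\vee\ra\ge0$ whenever $x_\alpha\ne0$. Let $\chi^\sharp$ be the rational cocharacter corresponding to $\chi$ under an invariant inner product. By~\eqref{eqn:kempf}, we have $|\phi+t\chi^\sharp|\ge|\phi|$ for all rational $t\ge0$. It follows that the weight $\la\chi,\phi\ra$ of $v'$ is nonnegative.
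\end{proof}

For a $\bG$-module $M$ and an arbitrary orbit $C$, define
\[
d_C(M)=\sum_j(\dim M_j)\,e^{\pi\mathrm ij/p}\in\mathbb C.
\]

\begin{prop}\label{prop:criterion}
Assume that $x^{[p]}=0$, and let $T$ be a tilting module. Then $d_C(T)$ is a nonnegative real number, and it is positive if and only if $C\subset\sV(T)$.
\end{prop}
\begin{proof}
Let $J=J(m,c)$ be a block of $T$ with $m<p$. We have $J\otimes J\cong\End_\bk(J)\otimes J(1,2c)$. Since $m$ is invertible in $\bk$, the trace shows that $J(1,2c)\mid J\otimes J$. Hence $J(1,2nc)\mid T^{\otimes2n}$ for all $n\geq1$, and Lemma~\ref{lem:bounded} forces $c\le0$. The same argument for $T^*$ gives $c\ge0$. So each nonfree block contributes $\sin(\pi m/p)/\sin(\pi/p)>0$ to $d_C(T)$. Free blocks contribute $0$.
\end{proof}

\section{Proof of the Humphreys conjecture}\label{sec:hum}

\subsection{Interpolation of character values}

We continue to assume that $\bG$ is quasi-simple and simply connected. Let $\Waff$ act on the Euclidean space $\bX\otimes\mathbb R$ without dilation or shift, with fundamental alcove
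\[
A=\{\xi\mid0<\la\xi,\alpha^\vee\ra<1\text{ for all }\alpha\in\Phi^+\}.
\]
Let $\rho$ be the half-sum of the positive roots. For a dominant weight $\lambda$, write $(\lambda+\rho)/p=w\nu$, where $\nu\in\overline A$ has stabilizer $W_\nu$, and $w$ is the longest element of $wW_\nu$. Then $w\in\fW$ labels the alcove whose lower closure contains $\lambda$, so $C(\lambda)=C_w$. The formula of Riche and Williamson~\cite[Theorem~8.9]{RW}, valid for all $p$, states that
\begin{equation}\label{eqn:rw}
[\tilt(\lambda)]=\sum_y{}^pn_{y,w}\,[\coweyl(p\,y\nu-\rho)],
\end{equation}
where $y$ runs over the elements of $\fW$ that are longest in $yW_\nu$.

Fix $C$, $x$, and $\phi$, with no condition on $x^{[p]}$. Let $\Phi_0$ be the set of positive roots orthogonal to $\phi$, and let $\Phi_1=\Phi^+\smallsetminus\Phi_0$. Put
\[
\delta(\xi)=\prod_{\alpha\in\Phi_0}\la\xi,\alpha^\vee\ra,\qquad
\theta(\xi)=\mathrm i^{-|\Phi_1|}\sum_{u\in W}\sgn(u)\,\delta(u\xi)\,e^{\pi\mathrm i\la u\xi,\phi\ra}.
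\]
The function $\theta$ is $W$-anti-invariant and does not depend on $p$.

\begin{lem}\label{lem:theta}
\begin{enumerate}
\item The function $\theta$ is an eigenfunction of the Laplacian, with eigenvalue $-\pi^2|\phi|^2$.
\item For a dominant weight $\eta$, we have $\theta((\eta+\rho)/p)=d_C(\coweyl(\eta))\,\theta(\rho/p)$.
\item We have $\theta(\rho/p)>0$ if $x^{[p]}=0$, and $\theta(\rho/p)=0$ otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
The polynomial $\delta$ is harmonic, since it is the anti-invariant of least degree for the Weyl group of $\Phi_0$. It is also constant in the direction dual to $\phi$. This gives~(1).

Write Weyl's character formula as
\[
\sum_{u\in W}\sgn(u)e^{\la u(\eta+\rho),z\ra}=(\operatorname{ch}\coweyl(\eta))(e^z)\prod_{\alpha\in\Phi^+}2\sinh\tfrac12\la\alpha,z\ra.
\]
Apply $\partial=\prod_{\alpha\in\Phi_0}\partial_{\alpha^\vee}$ and evaluate at $z=\pi\mathrm i\phi/p$. The factors indexed by $\Phi_0$ vanish at this point, so each of them must be differentiated exactly once. We obtain~(2), together with
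\[
\theta(\rho/p)=\kappa\,p^{-|\Phi_0|}\prod_{\alpha\in\Phi_1}2\sin\frac{\pi\la\alpha,\phi\ra}{2p},\qquad\kappa=\partial\Big(\prod_{\alpha\in\Phi_0}\alpha\Big).
\]
Here $\kappa>0$, because $\partial$ is a positive multiple of the differential operator dual to the polynomial $\prod_{\alpha\in\Phi_0}\alpha$.

The element $x^{[p]}$ has weight $2p$. If it is nonzero, then one of the sines vanishes. If it is zero, we claim that $\la\alpha,\phi\ra<2p$ for all roots $\alpha$, so that all the sines are positive. In type $A$, this holds because the Jordan blocks of the matrix $x$ have size at most $p$. In other types, $\operatorname{ad}x$ maps each weight space of weight $j\ge0$ in $\operatorname{Lie}\bG$ onto that of weight $j+2$~\cite[\S5.8]{J2}, and the claim follows from $(\operatorname{ad}x)^p=0$.
\end{proof}

Define a linear map $m\mapsto f_m$ from $\cM$ to analytic functions on $\bX\otimes\mathbb R$ by $f_{N_y}(\xi)=\theta(y\xi)$. It satisfies $f_{mz}(\xi)=f_m(z\xi)$ for $z\in\Waff$. With $\lambda$, $w$, and $\nu$ as above, we have
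\begin{equation}\label{eqn:value}
f_{{}^p\uN_w}(\nu)=|W_\nu|\;d_C(\tilt(\lambda))\;\theta(\rho/p).
\end{equation}
Indeed, the left side is $\sum_{y\in\fW}{}^pn_{y,w}\theta(y\nu)$. The terms in which $y\nu$ lies on a wall of the dominant chamber vanish. The remaining $y$ fill out whole cosets $yW_\nu$, on which ${}^pn_{y,w}$ is constant because $W_\nu$ fixes ${}^p\uN_w$. Now apply~\eqref{eqn:rw} and Lemma~\ref{lem:theta}(2).

\begin{lem}\label{lem:positive}
For $y\in\fW$, the function $f_{\uN_y}$ is real-valued, and is nonnegative on $\overline A$. It is identically zero if and only if $C\not\le C_y$.
\end{lem}
\begin{proof}
The statement does not involve $p$. For all sufficiently large primes $\ell$, we have ${}^\ell\uN_y=\uN_y$, every nilpotent element satisfies $x^{[\ell]}=0$, and~\eqref{eqn:hum} holds in characteristic $\ell$ by~\cite[Theorem~1.1]{AHR1}. Apply~\eqref{eqn:value}, Lemma~\ref{lem:theta}(3), and Proposition~\ref{prop:criterion} in characteristic $\ell$. At each point of $A\cap\frac1\ell\bX$, they show that $f_{\uN_y}$ is positive if $C\le C_y$, and zero otherwise. As $\ell$ varies, these points are dense in $\overline A$. The lemma follows by analyticity.
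\end{proof}

\subsection{Support varieties}

We return to the general group $\bG$ of the introduction.

\begin{thm}[Humphreys conjecture]\label{thm:hum}
Let $p$ be a good prime for $\bG$. For every dominant weight $\lambda$, we have $\sV(\tilt(\lambda))=\overline{C(\lambda)}$.
\end{thm}
\begin{proof}
The restriction of $\tilt(\lambda)$ to the derived subgroup is an external tensor product of indecomposable tilting modules for the quasi-simple factors, and both sides decompose accordingly. So we may assume that $\bG$ is quasi-simple. Let $w$ and $\nu$ be attached to $\lambda$ as above. Fix an orbit $C$, and consider
\[
f=f_{{}^p\uN_w}=\sum_{y\in\fW}m_{y,w}\,f_{\uN_y}.
\]
By~\eqref{eqn:value}, Lemma~\ref{lem:theta}(3), and Proposition~\ref{prop:criterion}, we have $C\subset\sV(\tilt(\lambda))$ if and only if $f(\nu)\ne0$. (When $x^{[p]}\ne0$, both conditions fail.)

If $C\not\le C_w$, then Theorem~\ref{thm:pcan} and Lemma~\ref{lem:positive} give $f=0$.

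If $C\le C_w$, then Lemma~\ref{lem:positive} shows that $f$ is nonnegative on $\overline A$ and not identically zero. Since $f$ is $W_\nu$-invariant, it is nonnegative on $W_\nu\overline A$, which contains a ball centered at $\nu$. By Lemma~\ref{lem:theta}(1), $f$ is superharmonic on this ball. So $f(\nu)$ is at least the mean of $f$ over the ball, and this mean is positive because $f$ is analytic and nonzero.
\end{proof}

\begin{thm}[Scheme-theoretic Humphreys conjecture]\label{thm:scheme}
Let $p>h$.
\begin{enumerate}
\item The annihilator in $\bk[\cN]$ of $H^\bullet(\bG_1,\tilt(C,X))$ is the prime ideal of $\overline C$.
\item For every dominant weight $\lambda$, the annihilator of $\Ext^\bullet_{\bG_1}(\tilt(\lambda),\tilt(\lambda))$ is the prime ideal of $\overline{C(\lambda)}$.
\end{enumerate}
\end{thm}
\begin{proof}
Part~(1) follows from Theorem~\ref{thm:ann} and (S6). The module in~(2) is the cohomology of the tilting module $\tilt(\lambda)^*\otimes\tilt(\lambda)$. By~(1), its annihilator is an intersection of prime ideals, and so is radical. Theorem~\ref{thm:hum} identifies its zero set.
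\end{proof}

\section{Application to \texorpdfstring{$p$}{p}-cells}\label{sec:cells}

Assume that $p>h$, and fix $C$, $x$, and $H$ as in \S\ref{ss:silt}. Let $\sT$ be the category of tilting $\bG$-modules $T$ with $\sV(T)\subset\overline C$. It is stable under direct summands and under tensoring with any tilting module. By Theorem~\ref{thm:hum}, it contains each $\tilt(C,X)$.

\subsection{Localization at an orbit}

For $T\in\sT$, (S5) and (S6) show that $H^\bullet(\bG_1,T)|_{\cN_C}$ is a vector bundle on $C$. Its fiber $F(T)$ at $x$ is a tilting $H$-module of $\Gm$-weight $0$. More precisely,
\begin{equation}\label{eqn:F}
F(\tilt(C,X))\cong X,\quad\text{and $F$ kills all other indecomposable objects of $\sT$.}
\end{equation}
For $T,T'\in\sT$, let $E(T',T)=F(T'^*\otimes T)$ be the fiber at $x$ of $\Ext^\bullet_{\bG_1}(T',T)$.

We define an additive category $\sA$. Its objects are finite direct sums of symbols $X\boxtimes T$, where $X$ is a tilting $H$-module and $T\in\sT$. We set
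\[
\Hom_\sA(X'\boxtimes T',X\boxtimes T)=\Hom_H(X',X\otimes E(T',T)),
\]
with composition induced by the Yoneda product. Tensoring the first factor with a tilting $H$-module, or the second with a tilting $\bG$-module, defines an endofunctor of $\sA$. There is a functor $\iota:\sT\to\sA$ with $\iota T=\bk\boxtimes T$. The Yoneda product also extends $F$ to a functor on $\sA$, with $F(X\boxtimes T)=X\otimes F(T)$.

\begin{lem}\label{lem:full}
The functor $\iota$ is full.
\end{lem}
\begin{proof}
By adjunction and~\eqref{eqn:F}, we must show that $\Hom_\bG(\bk,\tilt(C,X))\to X^H$ is surjective. A vector in $X^H$ defines a morphism $\cO\to\cS(C,X)\{a\}$ over $\cN_C$, which extends to $\cN$ by (S4). By (S6), the extension gives a $G$-invariant element of $R^a\Gamma(\cS(C,X))_{-a}\subset H^0(\bG_1,\tilt(C,X))$ with the required value at $x$.
\end{proof}

For a tilting $G$-module $N$, the $\phi_C$-weight spaces $N_i$ are tilting $H$-modules, by (S1).

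\begin{lem}\label{lem:dominant}
Every tilting $H$-module $X$ is a summand of a sum of such modules $N_i$.
\end{lem}
\begin{proof}
Consider the triangulated functor $D(\fg)\to\Db\mathsf{Rep}(H)$ that takes the part of $\Gm$-weight $0$ of the derived fiber at $x$. By (S2), it sends any equivariant coherent extension of $j_{C*}X$ to $X$. By Hilbert's syzygy theorem, $D(\fg)$ is generated by the objects $N\otimes\cO_\fg\la i\ra$ with $N$ tilting, and these are sent to the $N_i$. Since $\Db\mathsf{Rep}(H)$ is the homotopy category of tilting modules, $X$ is homotopy equivalent to a complex whose terms are sums of modules $N_i$. It is then a summand of the term in degree $0$.
\end{proof}

The use of Frobenius twists in the next proof is modelled on Bezrukavnikov's use of central sheaves in~\cite{B1}.

\begin{prop}\label{prop:surj}
The functor $\iota$ is essentially surjective.
\end{prop}
\begin{proof}
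Idempotents lift along surjections of finite-dimensional algebras. So by Lemma~\ref{lem:full}, the essential image of $\iota$ is closed under retracts. By Lemma~\ref{lem:dominant}, it suffices to show that it contains $N_i\boxtimes T$, for $N$ a tilting $G$-module and $T\in\sT$.

Inflate $N$ to $\bG$, and represent it in the derived category by a bounded complex $P^\bullet$ of tilting $\bG$-modules. For $T'\in\sT$, there is a spectral sequence of $G$-equivariant $\bk[\cN]$-modules
\[
E_1^{i,j}=\Ext^j_{\bG_1}(T',P^i\otimes T)\ \Longrightarrow\ N\otimes\Ext^{i+j}_{\bG_1}(T',T),
\]
compatible with precomposition by $\Ext^\bullet_{\bG_1}(T'',T')$. Over $\cN_C$, the columns and the abutment are equivariant sheaves on $C$, where taking the fiber at $x$ is exact. Grade everything by total degree. The fiber of the $i$th column then has $\Gm$-weight $i$. The differential $d_r$ raises the weight by $1$ and the column index by $r$, so it vanishes on fibers for $r\ge2$. Comparing with the weight spaces of the abutment, we obtain
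\begin{equation}\label{eqn:degen}
H^i\big(E(T',P^\bullet\otimes T)\big)\cong N_i\otimes E(T',T),
\end{equation}
compatibly with precomposition by $E(T'',T')$.

Thus $E(T',P^\bullet\otimes T)$ is a bounded complex of tilting $H$-modules with tilting cohomology. As there are no higher extensions between tilting modules, it is homotopy equivalent to its cohomology. We may therefore apply $\Hom_H(X',-)$ to~\eqref{eqn:degen}, and obtain an isomorphism of functors on $\sA$:
\[
H^i\big(\Hom_\sA(-,\iota(P^\bullet\otimes T))\big)\cong\Hom_\sA(-,N_i\boxtimes T).
\]
Representable functors are projective in the category of additive functors. A bounded complex of projective objects with projective cohomology splits, by descending induction on the degree. By Yoneda's lemma, $N_i\boxtimes T\mid\iota(P^i\otimes T)$.
\end{proof}

\subsection{Tensor ideals}

\begin{thm}\label{thm:cells}
Let $p>h$, and let $X$ and $Y$ be indecomposable tilting $H$-modules. The following are equivalent:
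\begin{enumerate}
\item $\tilt(C,Y)\mid\tilt(C,X)\otimes M$ for some tilting $\bG$-module $M$.
\item $Y\mid X'\otimes X$ for some tilting $H$-module $X'$.
\end{enumerate}
\end{thm}
\begin{proof}
Write $T_X=\tilt(C,X)$. By Proposition~\ref{prop:surj},~\eqref{eqn:F}, and the Krull--Schmidt theorem, every $L\in\sA$ has the following property, for every indecomposable $Y$:
\begin{equation}\label{eqn:detect}
Y\mid F(L)\quad\Longrightarrow\quad\iota T_Y\mid L.
\end{equation}
In particular, $\iota T_X\mid X\boxtimes T_\bk$. If~(1) holds, it follows that $\iota T_Y\mid X\boxtimes(T_\bk\otimes M)$. Applying $F$ gives~(2), with $X'=F(T_\bk\otimes M)$.

Conversely, if~(2) holds, then~\eqref{eqn:detect} gives $\iota T_Y\mid X'\boxtimes T_X$. By Proposition~\ref{prop:surj}, there is a module $M\in\sT$ with $\iota M\cong X'\boxtimes(T_X\otimes T_X^*)$. Since $T_X\mid T_X\otimes T_X^*\otimes T_X$, we get $\iota T_Y\mid\iota(M\otimes T_X)$. Lift the inclusion and the projection to $\sT$, using Lemma~\ref{lem:full}. Their composition is an element of the local ring $\End(T_Y)$ that maps to the identity of the nonzero object $\iota T_Y$. It is therefore invertible, and~(1) follows.
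\end{proof}

Call two indecomposable tilting modules \emph{equivalent} if each is a summand of the tensor product of the other with a tilting module.

\begin{cor}
For $p>h$, the Lusztig--Vogan bijection induces a bijection between antispherical $p$-cells and pairs consisting of a nilpotent orbit and an equivalence class of indecomposable tilting modules for its reductive centralizer. Thus~\cite[Conjecture~5.5]{AHR2} holds.
\end{cor}
\begin{proof}
By~\cite[\S7 and Lemma~8.8]{AHR1}, antispherical $p$-cells correspond to equivalence classes of indecomposable tilting $\bG$-modules, and every class contains some $\tilt(C,X)$. Equivalent modules have the same support variety, so by Theorem~\ref{thm:hum} the class determines $C$. Now apply Theorem~\ref{thm:cells}.
\end{proof}

\begin{thebibliography}{AMRW}

\bibitem[AH1]{AH1} P.~Achar and W.~Hardesty, \emph{Co-$t$-structures on derived categories of coherent sheaves and the cohomology of tilting modules}, arXiv:2012.06098.

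\bibitem[AH2]{AH2} P.~Achar and W.~Hardesty, \emph{Silting complexes of coherent sheaves and the Humphreys conjecture}, Duke Math. J. 173 (2024), 2397--2445; arXiv:2106.04268.

\bibitem[AHR1]{AHR1} P.~Achar, W.~Hardesty, and S.~Riche, \emph{On the Humphreys conjecture on support varieties of tilting modules}, Transform. Groups 24 (2019), 597--657.

\bibitem[AHR2]{AHR2} P.~Achar, W.~Hardesty, and S.~Riche, \emph{Conjectures on tilting modules and antispherical $p$-cells}, arXiv:1812.09960.

\bibitem[AMRW]{AMRW} P.~Achar, S.~Makisumi, S.~Riche, and G.~Williamson, \emph{Koszul duality for Kac--Moody groups and characters of tilting modules}, J. Amer. Math. Soc. 32 (2019).

\bibitem[AR1]{AR1} P.~Achar and S.~Riche, \emph{Reductive groups, the loop Grassmannian, and the Springer resolution}, Invent. Math. 214 (2018).

\bibitem[AR2]{AR2} P.~Achar and S.~Riche, \emph{Tilting modules for reductive algebraic groups: characters and support varieties}, arXiv:2511.05063.

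\bibitem[ABM]{ABM} R.~Anno, R.~Bezrukavnikov, and I.~Mirkovi\'c, \emph{Stability conditions for Slodowy slices and real variations of stability}, Mosc. Math. J. 15 (2015).

\bibitem[B1]{B1} R.~Bezrukavnikov, \emph{On tensor categories attached to cells in affine Weyl groups}, arXiv:math/0010089.

\bibitem[B2]{B2} R.~Bezrukavnikov, \emph{Cohomology of tilting modules over quantum groups and $t$-structures on derived categories of coherent sheaves}, Invent. Math. 166 (2006).

\bibitem[B3]{B3} R.~Bezrukavnikov, \emph{Perverse sheaves on affine flags and nilpotent cone of the Langlands dual group}, Israel J. Math. 170 (2009).

\bibitem[Bo]{Bo} M.~Bondarko, \emph{Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory 6 (2010).

\bibitem[C]{C} B.~Cooper, \emph{Support varieties of tilting modules for $\mathrm{GL}_n$}, Ph.D. thesis, University of Georgia, 2008.

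\bibitem[FP]{FP} E.~Friedlander and B.~Parshall, \emph{Support varieties for restricted Lie algebras}, Invent. Math. 86 (1986).

\bibitem[GM]{GM} G.~Georgiev and O.~Mathieu, \emph{Fusion rings for modular representations of Chevalley groups}, Contemp. Math. 175 (1994).

\bibitem[Ha]{Ha} W.~Hardesty, \emph{On support varieties and the Humphreys conjecture in type $A$}, Adv. Math. 329 (2018).

\bibitem[Hu]{Hu} J.~Humphreys, \emph{Comparing modular representations of semisimple groups and their Lie algebras}, in Modular interfaces, Amer. Math. Soc., 1997.

\bibitem[J1]{J1} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[J2]{J2} J.~C.~Jantzen, \emph{Nilpotent orbits in representation theory}, in Lie theory, Progr. Math. 228, 2004.

\bibitem[Je]{Je} L.~T.~Jensen, \emph{The ABC of $p$-cells}, Selecta Math. 26 (2020).

\bibitem[JW]{JW} L.~T.~Jensen and G.~Williamson, \emph{The $p$-canonical basis for Hecke algebras}, Contemp. Math. 683 (2017).

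\bibitem[L]{L} G.~Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo 36 (1989).

\bibitem[MR]{MR} C.~Mautner and S.~Riche, \emph{Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirkovi\'c--Vilonen conjecture}, J. Eur. Math. Soc. 20 (2018).

\bibitem[MO]{MO} V.~Mazorchuk and S.~Ovsienko, \emph{Finitistic dimension of properly stratified algebras}, Adv. Math. 186 (2004).

\bibitem[NPV]{NPV} D.~Nakano, B.~Parshall, and D.~Vella, \emph{Support varieties for algebraic groups}, J. Reine Angew. Math. 547 (2002).

\bibitem[O]{O} V.~Ostrik, \emph{Support varieties for quantum groups}, arXiv:q-alg/9711008.

\bibitem[P]{P} A.~Premet, \emph{Nilpotent orbits in good characteristic and the Kempf--Rousseau theory}, J. Algebra 260 (2003).

\bibitem[RW]{RW} S.~Riche and G.~Williamson, \emph{Smith--Treumann theory and the linkage principle}, Publ. Math. IH\'ES 136 (2022).

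\bibitem[Sh]{Sh} J.-Y.~Shi, \emph{The Kazhdan--Lusztig cells in certain affine Weyl groups}, Lecture Notes in Math. 1179, 1986.

\bibitem[Sp]{Sp} N.~Spaltenstein, \emph{Classes unipotentes et sous-groupes de Borel}, Lecture Notes in Math. 946, 1982.

\bibitem[SFB]{SFB} A.~Suslin, E.~Friedlander, and C.~Bendel, \emph{Support varieties for infinitesimal group schemes}, J. Amer. Math. Soc. 10 (1997).

\bibitem[X]{X} N.~Xi, \emph{The based ring of two-sided cells of affine Weyl groups of type $\tilde A_{n-1}$}, Mem. Amer. Math. Soc. 157 (2002).

\end{thebibliography}

\end{document}
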